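# Global solutions and energy cascades for nonlinear Klein–Gordon equations on the product space $\mathbb R\times\mathbb T^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study small solutions of quasilinear Klein–Gordon equations with quadratic nonlinearities on $\mathbb R\times\mathbb T^d$, where linear waves decay only like $t^{-1/2}$. Localized data of size $\varepsilon$ always give a lifespan of at least $e^{c_0/\varepsilon^2}$, and this is sharp. Under a null condition satisfied by every Lagrangian equation, solutions are global and undergo modified scattering. This holds for every mass $m>0$ if $d=1$, and for Diophantine $m^2$ if $d\ge2$. The arithmetic of the mass changes the dynamics: for $d\ge3$ and rational $m$, the defocusing cubic equation has global solutions with arbitrarily small data and unbounded Sobolev norms.

**Keywords:** Quasilinear Klein–Gordon equation, waveguide, null condition, modified scattering, growth of Sobolev norms.

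**Mathematics Subject Classification:** 35L72, 35L71, 35B40.

**Contents**

1. Introduction
2. Notation, norms and the resonant system
3. Preliminary estimates
4. Two key propositions and the proofs of Theorems 1.1 and 1.2
5. Proof of Proposition 4.1
6. Proof of Proposition 4.2
7. Proof of Theorem 1.3

Appendix A. The null condition for Lagrangian equations

## 1. Introduction

This paper concerns the initial value problem
$$\mathcal Pu:=(\partial_t^2-\Delta_{x,y}+m^2)u=F(u,\partial u,\partial^2u),\qquad (u,\dot u)(0)=(u_0,u_1),\tag{1.1}$$
for a real function $u$. Here $m>0$, $x\in\mathbb R$, $y\in\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ with $d\ge1$, and $\partial=(\partial_0,\dots,\partial_{d+1})=(\partial_t,\partial_x,\nabla_y)$. The nonlinearity is
$$F=\sum_{j,k=0}^{d+1}G^{jk}(u,\partial u)\,\partial_j\partial_ku+Q(u,\partial u).$$
The real smooth functions $G^{jk}=G^{kj}$ and $Q$ vanish at the origin to first and second order respectively. After dividing the equation by $1-G^{00}$ we may take $G^{00}=0$. We put
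$$\mathcal E_k(t)=\|u(t)\|_{H^{k+1}}+\|\dot u(t)\|_{H^k},\qquad \mathcal D_k(t)=\|u(t)\|_{W^{k,\infty}}+\|\dot u(t)\|_{W^{k,\infty}},$$
and assume, for an integer $N$, that
$$\|\langle x\rangle u_0\|_{H^{N+1}}+\|\langle x\rangle u_1\|_{H^N}\le\varepsilon.\tag{1.2}$$
Solutions are taken in $C_tH^{N+1}\cap C^1_tH^N$. Implicit constants may depend on $d,m,F,N$.

**Theorem 1.1.** *There is $N_0=N_0(d)$ with the following property. For $N\ge N_0$ there are $\bar\varepsilon,c_0>0$ such that, if (1.2) holds with $\varepsilon\le\bar\varepsilon$, then (1.1) has a unique solution on $[0,e^{c_0/\varepsilon^2}]$. On this interval $\mathcal E_N(t)\lesssim\varepsilon$ and $\mathcal D_2(t)\lesssim\varepsilon(1+t)^{-1/2}$.*

The global result uses a null condition, given in Definition 2.1. It is satisfied by the Euler–Lagrange equation of every Lagrangian
$$\tfrac12\big(\dot u^2-|\nabla_{x,y}u|^2-m^2u^2\big)+P(u,\partial u),\tag{1.3}$$
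with $P$ real, smooth and vanishing to third order at the origin. It also uses the following hypothesis.

**(H)** Either $d=1$, or $m^2$ is Diophantine: there are $c,C>0$ with $|m^2-a/b|\ge cb^{-C}$ for all integers $a$ and $b\ge1$.

Let $\omega_n=\sqrt{m^2+|n|^2}$. For $|x|<t$ write $t=\rho\cosh z$, $x=\rho\sinh z$.

**Theorem 1.2.** *Assume (H) and the null condition, and let $N\ge N_0$. If (1.2) holds with $\varepsilon$ small enough, the solution of (1.1) exists for all $t\ge0$ and has the following properties.*

*(i) $\mathcal D_2(t)\lesssim\varepsilon(1+t)^{-1/2}$, $\ \mathcal E_N(t)\lesssim\varepsilon(1+t)^{C\varepsilon^2}$ and $\mathcal E_{\lfloor N/6\rfloor}(t)\lesssim\varepsilon$.*

*(ii) There are $\kappa>0$ and a solution $a^\infty(\tau,z)$ of the resonant system (2.4) such that, uniformly in $(x,y)$ and for $t\ge1$,*
$$u=\mathbf 1_{|x|<t}\,2\operatorname{Re}\sum_{n\in\mathbb Z^d}\sqrt{\frac{2\pi}{\omega_n\rho}}\;e^{i(n\cdot y-\omega_n\rho-\pi/4)}\,a_n^\infty(\log t,z)+O(\varepsilon t^{-1/2-\kappa}).$$
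*If $d=1$, then $a_n^\infty(\tau,z)=a_n^\infty(0,z)e^{i\tau\phi_n(z)}$ with $\phi_n$ real.*

*(iii) If $F=\pm u^3$, then $\mathcal E_N(t)\lesssim\varepsilon$ for all $t\ge0$.*

For resonant masses, conclusion (iii) fails.

**Theorem 1.3.** *Let $d\ge3$ and $N\ge13$, and let $m^2$ be a sum of $d$ squares of rational numbers. For every $\varepsilon>0$ the equation $\mathcal Pu+u^3=0$ has a solution on $[0,\infty)$ whose data satisfy (1.2) and for which*
$$\limsup_{t\to\infty}\|u(t)\|_{H^{N+1}}=\infty.$$

**Remark 1.4.** Li, Tao and Yin [LTY] obtained the lifespan $e^{c/\varepsilon^2}$ on $\mathbb R^2\times\mathbb T$, and noted that their method gives $c\varepsilon^{-2}$ on $\mathbb R\times\mathbb T$. The lifespan in Theorem 1.1 is optimal for general $F$. Indeed, for $F=\dot u^2\partial_xu$ there are solutions independent of $y$ that break down before time $e^{C/\varepsilon^2}$ [H1, Proposition 7.8.8].

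**Remark 1.5.** When $d\ge2$, the masses excluded by (H) form a set of Hausdorff dimension zero. Theorem 1.3 covers every rational $m$, and every rational $m^2$ if $d\ge4$. For example, take the defocusing cubic equation on $\mathbb R\times\mathbb T^3$ and $N$ large. If $m=2^{1/4}$, every small localized solution stays small in $H^{N+1}$. If $m=1$, some are unbounded in that norm.

**Remark 1.6.** We do not decide whether quasilinear Lagrangian equations always have global small solutions when (H) fails, or whether Theorem 1.3 holds for $d=2$.

Earlier work falls into four groups.

• **The space $\mathbb R^n$, $n\ge2$.** Small localized solutions are global. This goes back to Klainerman [K] and Shatah [Sh], and for $n=2$ to [ST, OTT]. Weakly decaying data are treated in [HY].

• **The line.** Almost global existence is proved in [MTT, HTY]. Delort [D] found the null condition and proved global existence with a logarithmic phase correction; see also Stingo [St]. Cubic energy estimates and lifespan bounds for data without decay are in [HIT].

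• **Klein–Gordon equations on products.** With three or more unbounded directions, global existence is proved in [MSS, TY]. The case $\mathbb R^2\times\mathbb T$ is the subject of [LTY]. With a single unbounded direction, we know of no earlier almost global or global theorem for quadratic quasilinear equations.

• **Schrödinger equations on $\mathbb R\times\mathbb T^d$.** Hani, Pausader, Tzvetkov and Visciglia [HPTV] proved modified scattering for the semilinear cubic equation. They used it, together with the toy model of [CKSTT], to construct unbounded orbits. Nonresonant variants with bounded norms are in [GPT, WY, CS]. For further unbounded orbits see [X] and the recent preprint [Che]. The papers [HPTV] and [CS] are the closest analogues of Theorems 1.2 and 1.3.

We now describe the proofs. The quadratic terms are removed from the energy identity by a modified energy, in the spirit of [HITW, HY, HIT]. A single linear estimate controls both the high derivatives and the Lorentz boost of $u$. It involves a number of pointwise derivatives that does not depend on $N$, so Theorem 1.1 follows by interpolation.

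For Theorem 1.2 we apply Shatah's normal form and derive an asymptotic equation by stationary phase, following the scheme of [KP, HPTV]. The modes $e^{in\cdot y}$ carry infinitely many masses $\omega_n$. Only waves with equal velocity interact resonantly, so we parametrize frequencies by the rapidity $z$. The resonant system loses derivatives, but under (H) and the null condition it is generated by Hermitian matrices acting on the spheres $|n|=\text{const}$. It therefore conserves the norms we need.

For Theorem 1.3 we use a section of the mass shell by a null hyperplane. This section is a paraboloid, as in the familiar light-front reduction, and its resonant quadruples are rectangles. The coefficients of the resonant system depend on the frequency, which destroys the symmetry behind the toy model of [CKSTT]. Instead, one large mode and many weak modes drive a much smaller wave along a chain of rectangles. The rectangles are placed so that the nonlinear frequency shifts cancel. Chains of resonances driven by an external potential were used for a linear Schrödinger equation by Chabert [Cha]. The coupling constants along our chain are those of perfect state transfer [CDEL].

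Sections 2 and 3 contain definitions and auxiliary estimates. Section 4 derives Theorems 1.1 and 1.2 from two propositions, which are proved in Sections 5 and 6. Section 7 proves Theorem 1.3 and is independent of Sections 3–6. Appendix A checks the null condition for (1.3).

## 2. Notation, norms and the resonant system

### 2.1. Fourier multipliers

Write $X=(x,y)$ and $\zeta=(\xi,n)$. The symbols $\nabla$ and $\partial^\alpha$ denote derivatives in $X$. The Fourier transform is normalized by $f=\sum_n\int e^{i\zeta\cdot X}\hat f(\zeta)\,d\xi$. We write $\Lambda$ both for $\Lambda(\zeta)=\sqrt{m^2+|\zeta|^2}$ and for the corresponding operator. The operator $\Lambda^{-1}$ has an integrable, exponentially decaying kernel.

For a smooth function $\mathfrak m$ on $(\mathbb R^{d+1})^r$, let $\mathfrak m[f_1,\dots,f_r]$ be the multilinear Fourier multiplier with symbol $\mathfrak m$. The symbol $1$ gives the product. We call $\mathfrak m$ *temperate* if it and each of its derivatives are polynomially bounded.

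For any function $\phi(t,X)$ put $\phi_\pm=\frac12(\phi\pm i\Lambda^{-1}\dot\phi)$. Then
$$\phi=\phi_++\phi_-,\qquad(\partial_t\pm i\Lambda)\phi_\pm=\pm\tfrac i2\Lambda^{-1}\mathcal P\phi.\tag{2.1}$$
For signs $\mu,\nu$ set $\Phi_{\mu\nu}=\Lambda(\zeta_1+\zeta_2)-\mu\Lambda(\zeta_1)-\nu\Lambda(\zeta_2)$.

The letter $\ell$ denotes a loss of derivatives. It depends only on $d$ and may increase from line to line. The letter $\kappa$ denotes a positive constant, independent of $\varepsilon$, which may decrease from line to line.

### 2.2. The $Y$-norms and $Z$-norms

The boost $L=t\partial_x+x\partial_t$ commutes with $\mathcal P$. It equals $\partial_z$ in the coordinates $(\rho,z)$. Put
$$\Lambda_n(z)=\omega_n\cosh z,\qquad f^\sharp_n(z)=\hat f(\omega_n\sinh z,n),$$
$$\|f\|_{Y^k}=\|\langle x\rangle^{3/4}f\|_{H^k},\qquad\|a\|_{Z^k}=\sup_{z\in\mathbb R}\Big(\sum_n\Lambda_n(z)^{2k}|a_n(z)|^2\Big)^{1/2}.$$

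### 2.3. The resonant system and the null condition

For $p=(p^0,\zeta)$ let $e_p=e^{i(\zeta\cdot X-p^0t)}$. Then $\mathcal Pe_p=\mathcal P(p)e_p$, where $\mathcal P(p)=\Lambda(\zeta)^2-(p^0)^2$. If $\mathcal P(p)=\mathcal P(p')=0$, the reversed Cauchy–Schwarz inequality gives $|\mathcal P(p+p')|\ge m^2$.

Let $F_2,F_3$ be the quadratic and cubic Taylor parts of $F$, viewed as symmetric multilinear differential expressions. Define their symbols by $F_2(e_p,e_{p'})=F_2(p,p')e_{p+p'}$, and likewise for $F_3$. When $\mathcal P(p_j)=0$ for $j=1,2,3$, define
$$\mathcal A(p_1,p_2,p_3)=F_3(p_1,p_2,p_3)+\frac23\sum_{\rm cyclic}\frac{F_2(p_1,p_2+p_3)\,F_2(p_2,p_3)}{\mathcal P(p_2+p_3)}.\tag{2.2}$$
To interpret this number, take parameters $s_1,s_2,s_3$ and set
$$u=u^{(1)}+u^{(2)},\qquad u^{(1)}=\sum_js_je_{p_j},\qquad u^{(2)}=\sum_{j,k}s_js_k\frac{F_2(p_j,p_k)}{\mathcal P(p_j+p_k)}e_{p_j+p_k}.\tag{2.3}$$
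Then $F_2(u)+F_3(u)-\mathcal Pu=O(|s|^3)$, and the coefficient of $s_1s_2s_3$ in this expression is $6\mathcal A\,e_{p_1+p_2+p_3}$.

Let $p_n=p_n(z)=(\omega_n\cosh z,\omega_n\sinh z,n)$. Let $\Gamma_n$ be the set of $(n_1,n_2,n_3)$ with
$$n_1+n_2-n_3=n,\qquad\omega_{n_1}+\omega_{n_2}-\omega_{n_3}=\omega_n.$$
The *resonant system*, in which $z$ is a parameter, is
$$\partial_\tau a_n=\mathcal R(a)_n:=3\pi i\sum_{\Gamma_n}\frac{\mathcal A(p_{n_1},p_{n_2},-p_{n_3})}{\sqrt{\omega_n\omega_{n_1}\omega_{n_2}\omega_{n_3}}}\,a_{n_1}a_{n_2}\overline{a_{n_3}}.\tag{2.4}$$
Its coefficients satisfy
$$|\mathcal A|+|\partial_z\mathcal A|\lesssim(\Lambda_{n_1}\Lambda_{n_2}\Lambda_{n_3})^\ell.\tag{2.5}$$
Thus $\mathcal R$ comes from a bounded real-trilinear map from $Z^{k+\ell}$ to $Z^k$, for every $k\ge0$.

Write $n\sim n'$ to mean $n=n'$ if $d=1$, and $|n|=|n'|$ if $d\ge2$.

**Definition 2.1.** $F$ satisfies the *null condition* if
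$$\mathcal A(p_{n_1},p_{n_2},-p_{n_3})=\overline{\mathcal A(p_n,p_{n_3},-p_{n_2})}$$
for all $z$, whenever $n=n_1+n_2-n_3$, $n_1\sim n$ and $n_2\sim n_3$.

For $d=1$ this says that $\mathcal A(p_n,p_k,-p_k)$ is real for all $n,k,z$.

## 3. Preliminary estimates

We use the Moser estimates and the standard product estimate
$$\|\nabla^af\,\nabla^bg\|_{L^2}\lesssim\|f\|_{W^{k,\infty}}\|g\|_{H^s}+\|f\|_{H^s}\|g\|_{W^{k,\infty}}\qquad(a,b\le s,\ a+b\le s+k).\tag{3.1}$$
This is immediate if $\min(a,b)\le k$. Otherwise it is the Gagliardo–Nirenberg product inequality applied to $\nabla^kf$ and $\nabla^kg$.

**Lemma 3.1.** *If $\mathfrak m$ is temperate, there is $\ell$ such that*
$$\mathfrak m[f_1,\dots,f_r](X)=\sum_{|\alpha_j|\le\ell}\int_{(\mathbb R^{d+1})^r}\mathcal K_\alpha(X')\prod_j\partial^{\alpha_j}f_j(X-X_j')\,dX',\qquad\langle X'\rangle\mathcal K_\alpha\in L^1.$$
*In particular Hölder's inequality holds for $\mathfrak m[\cdot]$ with a loss of $\ell$ derivatives on each factor, and a weight $\langle x\rangle$ can be moved onto any one factor.*

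*Proof.* For $k$ large, $\mathfrak m\prod_j\langle\zeta_j\rangle^{-2k}$ has integrable derivatives up to order $r(d+1)+2$. Take its inverse Fourier transform as the kernel, and apply it to the functions $(1-\Delta)^kf_j$. ∎

For the symbols used below, this $\ell$ depends only on $d$.

**Lemma 3.2.** *(i) One has $|\Phi_{\mu\nu}|\gtrsim1/\min\{\Lambda(\zeta_1),\Lambda(\zeta_2),\Lambda(\zeta_1+\zeta_2)\}$. Hence $1/\Phi_{\mu\nu}$ is temperate.*

*(ii) Assume (H). Let $\lambda\ge2$, $|n_j|\le\lambda$ and $\sigma_j=\pm$ for $j=1,2,3$. Put $n=\sum\sigma_jn_j$ and $\varpi=\sum\sigma_j\omega_{n_j}$. Then either $|\omega_n-\varpi|\gtrsim\lambda^{-C}$, or, after a permutation of the indices, $\sigma=(+,+,-)$, $n_1\sim n$ and $n_2\sim n_3$.*

*Proof.* (i) This is well known; compare [IP, Lemma 5.1]. By symmetry it suffices to bound $\Lambda_1+\Lambda_2-\Lambda(\zeta_1+\zeta_2)$, where $\Lambda_j=\Lambda(\zeta_j)$ and $\Lambda_1\le\Lambda_2$. If $\Lambda(\zeta_1+\zeta_2)\le\Lambda_1$, it is at least $m$. Otherwise write $|\zeta_j|=m\sinh r_j$ and use
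$$(\Lambda_1+\Lambda_2)^2-\Lambda(\zeta_1+\zeta_2)^2\ge2m^2\cosh(r_2-r_1)\ge m^2\Lambda_2/\Lambda_1.$$

(ii) The signs $(-,-,-)$ are trivial. For $(+,+,+)$ and $(+,-,-)$, apply twice the inequality $\omega_a+\omega_b-\omega_{a+b}\gtrsim\lambda^{-1}$ from (i). It remains to treat $(+,+,-)$.

If $d=1$, then with $\omega(s)=\sqrt{m^2+s^2}$,
$$\omega_n-\varpi=\int_0^{n_1-n_3}\!\!\int_0^{n_2-n_3}\omega''(n_3+s+s')\,ds\,ds'.$$
Since $\omega''\gtrsim\lambda^{-3}$ on the range of integration, the claim follows.

If $d\ge2$, put
$$S=(\omega_{n_1}+\omega_{n_2})^2,\qquad e=|n_1|^2+|n_2|^2,\qquad g=(|n_1|^2-|n_2|^2)^2.$$
Define $S',e',g'$ in the same way from $n_3,n$. Then $S+g/S=4m^2+2e$, and the same holds with primes. With $h=|S-S'|$, subtraction gives
$$g-g'=2(e-e')S+O(\lambda^6h).$$
We may assume that $\lambda^6h$ is small. If $e=e'$, the integers $g$ and $g'$ are equal, so $\{|n_1|,|n_2|\}=\{|n_3|,|n|\}$. This is the second alternative.

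If $e\ne e'$, then $S=r+O(\lambda^6h)$ with $r=(g-g')/(2e-2e')\ge m^2$. Hence
$$4m^2=r+g/r-2e+O(\lambda^{10}h).$$
The rational number on the right has denominator $O(\lambda^6)$. So (H) gives $h\gtrsim\lambda^{-C}$, which is the first alternative. ∎

**Lemma 3.3 (Stationary phase).** *Let $r\le3$, $\lambda\ge2$ and $t\ge1$. Let $\mathcal O\subset\mathbb R^r$ be a ball of radius at most $\lambda^{C_0}$. Let $b\in C_c^\infty(\mathcal O)$, let $\phi$ be real, and suppose that the derivatives of order at most $20$ of $b$ and $\nabla\phi$ are bounded by $\lambda^{C_0}$ on $\mathcal O$.*

*(i) If $|\nabla\phi|\ge\lambda^{-C_0}$ on $\operatorname{supp}b$, then $\int e^{it\phi}b=O(\lambda^Ct^{-3})$.*

*(ii) Let $v_0\in\mathcal O$ be a critical point at distance at least $1$ from $\partial\mathcal O$, and suppose $|\nabla\phi(v)|\ge\lambda^{-C_0}|v-v_0|$ on $\mathcal O$. Then*
$$\int e^{it\phi}b=\Big(\frac{2\pi}t\Big)^{r/2}\frac{e^{it\phi(v_0)+\frac{i\pi}4\operatorname{sgn}\phi''(v_0)}}{|\det\phi''(v_0)|^{1/2}}\,b(v_0)+O(\lambda^Ct^{-r/2-1}).$$
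*Here $C$ depends only on $C_0$.*

*Proof.* For (i), integrate by parts three times. For (ii), substitute $v=v_0+\lambda^{-C_1}|\phi''(v_0)|^{-1/2}v'$ with $C_1$ large. By (i) we may cut off smoothly to $|v'|\le1$. There $\lambda^{2C_1}(\phi-\phi(v_0))$ is close in $C^{20}$ to $\frac12\sum\pm(v_j')^2$. The usual stationary phase formula [H2, Theorem 7.7.5] then applies with uniform constants and with parameter $t\lambda^{-2C_1}$. ∎

Fix an even $\chi\in C_c^\infty(-1,1)$ equal to $1$ near $0$, and put $f^\lambda=\chi(|\nabla|/\lambda)\big(\chi(x/\lambda)f\big)$. For $\lambda\ge2$,
$$\|f^\lambda\|_{Y^k}\lesssim\|f\|_{Y^k},\qquad\|f-f^\lambda\|_{L^2}\lesssim\lambda^{-3/4}\|f\|_{Y^1},\qquad|\partial_\xi^j\widehat{f^\lambda}|\lesssim_j\lambda^j\|f\|_{Y^0}.\tag{3.2}$$

**Lemma 3.4 (Embeddings and dispersion).** *For $k\ge4$ and $|h|\le1$,*
$$\|f\|_{W^{k,1}}\lesssim\|f\|_{Y^k}\lesssim\|\langle x\rangle f\|_{L^2}^{3/4}\|f\|_{H^{4k}}^{1/4},\qquad\|f\|_{W^{k-1,1}}\lesssim\|f\|_{L^2}^{1/k}\|f\|_{Y^k}^{1-1/k},\tag{3.3}$$
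$$\|f^\sharp\|_{Z^{k-\ell}}\lesssim\|f\|_{W^{k,1}},\qquad\|f^\sharp(\cdot+h)-f^\sharp\|_{Z^{k-\ell}}\lesssim|h|^{1/8}\|f\|_{Y^k},\tag{3.4}$$
$$\|e^{-it\Lambda}f\|_{L^\infty}\lesssim(1+t)^{-1/2}\|f\|_{W^{\ell,1}}.\tag{3.5}$$
*For $t\ge1$,*
$$e^{-it\Lambda}f=\mathbf 1_{|x|<t}\sum_n\sqrt{\frac{2\pi}{\omega_n\rho}}\,e^{i(n\cdot y-\omega_n\rho-\pi/4)}\Lambda_n(z)f_n^\sharp(z)+O\big(t^{-1/2-\kappa}\|f\|_{Y^\ell}\big),\tag{3.6}$$
*and the sum is $O(t^{-1/2}\|f^\sharp\|_{Z^\ell})$.*

*Proof.* For (3.3), decompose $f$ into pieces supported where $\langle x\rangle\approx2^j$. On each piece use Sobolev interpolation and $\|\cdot\|_{L^1}\lesssim2^{j/2}\|\cdot\|_{L^2}$. The sums converge because $\frac34(1-\frac1k)>\frac12$.

The first bound in (3.4) follows from $|\hat f|\lesssim\Lambda^{-k}\|f\|_{W^{k,1}}$. For the second, note that $\|\langle x\rangle^{1/8}\partial^\alpha f\|_{L^1}\lesssim\|f\|_{Y^k}$ for $|\alpha|\le k$. Thus $\zeta^\alpha\hat f$ is $\frac18$-Hölder in $\xi$. Shifting $z$ by $h$ changes $\xi$ by $O(\Lambda_n|h|)$.

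Since $\partial_\xi^2\Lambda\ge m^2\Lambda^{-3}$, van der Corput's lemma on unit intervals shows that the kernel of $e^{-it\Lambda}\Lambda^{-2d-4}$ is $O((1+t)^{-1/2})$. This gives (3.5).

The bound for the sum in (3.6) follows from $\rho=t/\cosh z$. To prove (3.6), first replace $f$ by $f^\lambda$. For $|n|\le\lambda$ the phase $\phi=\xi x/t-\Lambda(\xi,n)$ satisfies $-\phi''\gtrsim\lambda^{-3}$ on $|\xi|\le3\lambda$. Its only possible critical point is $\xi=\omega_n\sinh z$, where $t\phi=-\omega_n\rho$ and $\phi''=-(\omega_n\cosh^3z)^{-1}$. If this point exists and lies in $|\xi|\le2\lambda$, apply Lemma 3.3(ii). Otherwise apply Lemma 3.3(i); the corresponding term of the sum then vanishes.

This proves (3.6) for $f^\lambda$ with error $O(\lambda^Ct^{-3/2}\|f\|_{Y^0})$. By (3.2)–(3.5), the contribution of $f-f^\lambda$ to either side is $O(t^{-1/2}\lambda^{-c}\|f\|_{Y^\ell})$ for some $c>0$. Take $\lambda=2t^\vartheta$ with $\vartheta>0$ small. ∎

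## 4. Two key propositions and the proofs of Theorems 1.1 and 1.2

Put $U^\pm=\Lambda u_\pm=\frac12(\Lambda u\pm i\dot u)$ and $U=U^+$. Then $u=\Lambda^{-1}(U^++U^-)$ and $\dot u=-i(U^+-U^-)$. Since $F$ does not contain $\partial_t^2u$, we can write $\frac i2F_2(u)=\sum_{\mu,\nu}\mathfrak q_{\mu\nu}[U^\mu,U^\nu]$ with temperate symbols. Define
$$\mathfrak b_{\mu\nu}=\frac{\mathfrak q_{\mu\nu}}{i\Phi_{\mu\nu}},\qquad B=\sum_{\mu,\nu}\mathfrak b_{\mu\nu}[U^\mu,U^\nu],\qquad\psi=U-B,\qquad V=e^{it\Lambda}\psi.$$
By (2.1), every function $u$, real or complex, satisfies
$$(\partial_t+i\Lambda)\psi=\tfrac i2\big(\mathcal Pu-F_2(u)\big)-\mathcal S(\mathcal Pu,U),\tag{4.1}$$
where
$$\mathcal S(g,U)=\tfrac i2\sum_{\mu,\nu}\big(\mu\,\mathfrak b_{\mu\nu}[g,U^\nu]+\nu\,\mathfrak b_{\mu\nu}[U^\mu,g]\big).$$
For a solution of (1.1), the right side of (4.1) vanishes to third order. Its cubic part is
$$\mathcal C(U)=\tfrac i2F_3(u)-\mathcal S(F_2(u),U)=\sum_{\sigma\in\{\pm\}^3}\mathfrak c_\sigma[U^{\sigma_1},U^{\sigma_2},U^{\sigma_3}].\tag{4.2}$$
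We take the temperate symbols $\mathfrak c_\sigma$ to be invariant under permutations of the pairs $(\sigma_j,\zeta_j)$. For real $u$ we have $U^-=\overline U$. With this convention, set $\mathcal C_t(g)=e^{it\Lambda}\mathcal C(e^{-it\Lambda}g)$.

**Proposition 4.1 (Energy and weighted estimates).** *There are $K=K(d)\ge3$ and $N_0=N_0(d)$ such that the following holds for $N\ge N_0$ and small $\varepsilon$. Let $u$ solve (1.1) on $[0,T_0]$ with data satisfying (1.2). Suppose that*
$$\mathcal D_K(t)\le\varepsilon_1(1+t)^{-1/2}\ \text{ on }[0,T_0],\qquad\varepsilon\le\varepsilon_1\le\varepsilon^{1/2}.\tag{4.3}$$
*Then, with $M=\lfloor N/5\rfloor$ and $\delta=C\varepsilon_1^2$,*
$$\mathcal E_N(t)+\|V(t)\|_{Y^M}\lesssim\varepsilon(1+t)^\delta,\tag{4.4}$$
$$\|B\|_{H^M}\lesssim\varepsilon,\qquad\|B\|_{W^{K,\infty}}\lesssim\varepsilon(1+t)^{-2/3},\qquad\|\partial_tV-\mathcal C_t(V)\|_{L^2}\lesssim\varepsilon(1+t)^{-4/3}.\tag{4.5}$$
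*The constants do not depend on $\varepsilon$, $\varepsilon_1$ or $T_0$.*

**Proposition 4.2 (Asymptotic equation).** *Assume in addition (H), and let $a=V^\sharp$. For $1\le T\le t\le\min(2T,T_0)$,*
$$\Big\|a(t)-a(T)-\int_T^t\mathcal R(a(s))\frac{ds}s\Big\|_{Z^{M-\ell}}\lesssim\varepsilon T^{-\kappa}.$$

We also use the classical local theory (see [H1, Chapter 6]). Solutions exist locally, are unique, and depend continuously on the data. They preserve smoothness and compact support. They can be continued as long as $\mathcal D_2$ stays small and $\mathcal E_N$ stays bounded. Below, $N_0$ is large compared with $K$ and $\ell$.

### Proof of Theorem 1.1

Take $\varepsilon_1=C_1\varepsilon$ with $C_1$ large. Then (4.3) holds for a short time. As long as it holds, the identity $U=e^{-it\Lambda}V+B$, together with (3.3), (3.5) and Proposition 4.1, gives
$$\mathcal D_K(t)\le C_2\,\varepsilon(1+t)^{-1/2+CC_1^2\varepsilon^2},$$
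where $C_2$ is independent of $C_1$. Fix $C_1\ge4C_2$. Then choose $c_0$ so that $(1+t)^{CC_1^2\varepsilon^2}\le2$ for $t\le e^{c_0/\varepsilon^2}$ and small $\varepsilon$. On this interval (4.3) improves by a factor $2$. A continuity argument and (4.4) finish the proof. ∎

### Proof of Theorem 1.2

**Step 1: Global existence.** By Lemma 3.2(ii), $\Gamma_n$ is the union of the set $\{n_1\sim n,\ n_2\sim n_3\}$ and its image under $n_1\leftrightarrow n_2$. The two sets meet where all four indices are equivalent. Hence $\mathcal R(a)=i\mathcal H(a)a$, where $\mathcal H_{nn_1}(a)=0$ unless $n_1\sim n$, and in that case
$$\mathcal H_{nn_1}(a)=3\pi\sum_{\substack{n_2\sim n_3\\ n_2-n_3=n-n_1}}(2-\mathbf 1_{n_2\sim n})\frac{\mathcal A(p_{n_1},p_{n_2},-p_{n_3})}{\omega_n\omega_{n_2}}\,a_{n_2}\overline{a_{n_3}}.$$
Thus $\mathcal H(a)$ is block diagonal with finite blocks. The null condition says that it is Hermitian.

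Assume (4.3) with $\varepsilon_1=C_1\varepsilon$. For $t\in[T,2T]$ let $\tilde a(t)=a(T)+\int_T^t\mathcal R(a)\,ds/s$. By (3.4), (4.4) and Proposition 4.2, with $M'=M-\ell$,
$$\|a-\tilde a\|_{Z^{M'}}+\|t\partial_t\tilde a-i\mathcal H(\tilde a)\tilde a\|_{Z^{M'}}\lesssim\varepsilon T^{-\kappa}.\tag{4.6}$$
Fix $z$, and let $w_n$ be a weight depending only on $|n|$, with $0\le w_n\le\Lambda_n(z)^{M'}$. It commutes with $\mathcal H$. Therefore (4.6) gives
$$\big|\,\|wa(t,z)\|_{\ell^2}-\|wa(T,z)\|_{\ell^2}\big|\lesssim\varepsilon T^{-\kappa}.\tag{4.7}$$
Summing over dyadic $T$, we obtain $\|a(t)\|_{Z^{M'}}\lesssim\varepsilon$.

Now apply (3.6) to $\partial^\alpha V$ for $|\alpha|\le K$, or (3.5) if $t\le1$, and use (4.4) and (4.5). This yields $\mathcal D_K(t)\le C_2\varepsilon(1+t)^{-1/2}$ with $C_2$ independent of $C_1$. For $C_1\ge2C_2$ the continuity argument closes for all time. Finally,
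$$\|V\|_{H^k}^2\approx\int\sum_n\Lambda_n(z)^{2k+1}|a_n(z)|^2\,dz\lesssim\|a\|_{Z^{k+1}}^2.\tag{4.8}$$
Together with (4.4) and (4.5), this proves (i).

**Step 2: Modified scattering.** Fix $z$ and write $|a|_k=\|\Lambda_n(z)^ka_n\|_{\ell^2}$. All bounds in this step are uniform in $z$. By (2.5) there is $k=k(d)\ge d+1$ such that
$$|(\mathcal H(a)-\mathcal H(a'))a'|_k\lesssim|a-a'|_k\,(|a|_k+|a'|_k)\,|a'|_{3k}.$$
We may assume $M'\ge3k+\ell$. Suppose that $a,a'$ have size $O(\varepsilon)$ in $|\cdot|_{M'}$ and solve (2.4) up to errors $r,r'$. Since $\mathcal H(a)$ is Hermitian,
$$\big|\partial_\tau|a-a'|_k\big|\lesssim\varepsilon^2|a-a'|_k+|r|_k+|r'|_k.\tag{4.9}$$
For finitely supported data, (2.4) is a finite system of ODEs that conserves every $|\cdot|_j$. By (4.9), its global flow extends to all data of size $O(\varepsilon)$ in $|\cdot|_{M'}$.

Let $a^j$ be the solution of (2.4) that equals $V^\sharp(2^j,z)$ at $\tau=j\log2$. By (4.6) and (4.9),
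$$|V^\sharp(t)-a^j(\log t)|_k\lesssim\varepsilon2^{-j\kappa}\qquad(2^j\le t\le2^{j+1}).$$
Using (4.9) backward in time, we get $|a^{j+1}-a^j|_k\lesssim\varepsilon2^{-j(\kappa-C\varepsilon^2)}$ on $[0,(j+1)\log2]$. So $a^j$ converges to a solution $a^\infty$, and
$$\|V^\sharp(t)-a^\infty(\log t)\|_{Z^k}\lesssim\varepsilon t^{-\kappa/2}.$$
Since $u=2\operatorname{Re}\Lambda^{-1}(e^{-it\Lambda}V+B)$, the expansion in (ii) follows from (3.6) and (4.5). If $d=1$, then $\mathcal H(a)$ is real and diagonal and depends only on the conserved moduli $|a_n|$. This gives the last assertion of (ii).

**Step 3: The top norm for $F=\pm u^3$.** Here $B=0$. Let $\Pi$ be the Fourier projection onto $\{\Lambda\le\lambda\}$, with $\lambda=T^{\kappa/(2N+2)}$. Apply (4.7) to a constant multiple of the weight $\Lambda_n^{N+1/2}\mathbf 1_{\Lambda_n\le\lambda}$, and integrate over $\cosh z\le\lambda/m$. This shows that $\|\Lambda^N\Pi U\|_{L^2}$ varies on $[T,2T]$ by $O(\varepsilon\lambda^{N+1}T^{-\kappa})$.

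Since $(\partial_t+i\Lambda)U=\frac i2F$, the norm $\|\Lambda^N(1-\Pi)U\|_{L^2}$ varies by at most
$$C\lambda^{-1}\int_T^{2T}\|u^3\|_{H^{N+1}}\,dt\lesssim\varepsilon\lambda^{-1}T^\delta.$$
For small $\varepsilon$ both bounds are summable over dyadic $T$. This proves (iii). ∎

## 5. Proof of Proposition 4.1

By approximation, and after doubling $\varepsilon_1$, we may assume that the data lie in $C_c^\infty$.

### 5.1. A cubic energy estimate for linear systems

Let $w$ be a smooth real vector-valued function, compactly supported in $x$, that solves
$$\mathcal Pw=\sum g^{jk}\partial_j\partial_kw+\sum b^j\partial_jw+cw+h+h'.\tag{5.1}$$
The $g^{jk}=g^{kj}$ are real scalars with $g^{00}=0$, and $b^j,c$ are real matrices. All coefficients are smooth with bounded derivatives. Put $e(t)=\|w\|_{H^1}+\|\dot w\|_{L^2}$.

**Lemma 5.1.** *There is $K_0=K_0(d)$ with the following property. Suppose that $\theta(t)$ is small enough and that:*

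*(a) every entry $a$ of $g,\partial g,b,c$ satisfies $\|(a,\dot a)\|_{W^{K_0,\infty}}\le\theta$ and $\|\mathcal Pa\|_{W^{K_0,\infty}}\le\theta^2$;*

*(b) there is $v$ with $\|h'\|_{L^2}+\|v\|_{H^1}\le\theta e$ and $\|(\partial_t+i\Lambda)v-h'\|_{L^2}\le\theta^2e$.*

*Then there is $E(t)\approx e(t)^2$ such that $|E'|\lesssim\theta^2e^2+e\|h\|_{L^2}$.*

*Proof.* We use the calculus of the classes $S^r=S^r_{1,0}$ with the standard quantization $\operatorname{Op}$ [H2, §18.1]. It applies on $\mathbb R\times\mathbb T^d$ to symbols periodic in $y$. Each estimate below involves finitely many seminorms, and this determines $K_0$.

Let $\Sigma^r$ be the class of symbols $\mathfrak m(\eta,\zeta)$ such that
$$|\partial_\eta^\alpha\partial_\zeta^\beta\mathfrak m|\lesssim\langle\eta\rangle^{C_{\alpha\beta}}\langle\zeta\rangle^{r-|\beta|}\quad\text{for all }\alpha,\beta.$$
For such $\mathfrak m$, the operator $\mathfrak m[a,\cdot]$ has symbol $\mathfrak m(-i\nabla,\zeta)a$. By Lemma 3.1 in the variable $\eta$, this symbol lies in $S^r$, and each seminorm is bounded by some $\|a\|_{W^{k,\infty}}$.

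**Step 1: Diagonalization.** With sums over spatial indices, put
$$g_0=\sum g^{0j}\zeta_j,\qquad\tilde\Lambda=\Big(\Lambda^2+\sum g^{jk}\zeta_j\zeta_k+g_0^2\Big)^{1/2},$$
$$W_\mu=\dot w-i\operatorname{Op}(g_0+\mu\tilde\Lambda)w,\qquad W_\mu^0=\dot w-i\mu\Lambda w.$$
Then $\|W_\mu-W_\mu^0\|_{L^2}\lesssim\theta e$. Equation (5.1) reads
$$\ddot w-2i\operatorname{Op}(g_0)\dot w+\operatorname{Op}(\tilde\Lambda^2-g_0^2)w=O_{L^2}(\theta e+\|h\|_{L^2}).$$
By the composition formula, the left side equals $(\partial_t-i\operatorname{Op}(g_0-\mu\tilde\Lambda))W_\mu+O_{L^2}(\theta e)$. Hence
$$\partial_tW_\mu=-i\mu\Lambda W_\mu+i\operatorname{Op}(q_\mu)W_\mu+O_{L^2}(\theta e+\|h\|_{L^2}),\tag{5.2}$$
where $q_\mu=g_0-\mu(\tilde\Lambda-\Lambda)$ is real, scalar, and of size $O(\theta)$ in $S^1$.

**Step 2: The standard energy.** Let
$$E_0=\int|\dot w|^2+|\nabla w|^2+m^2|w|^2+\sum_{j,k\ge1}g^{jk}\partial_jw\cdot\partial_kw.$$
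After integration by parts, $E_0'-2\int(h+h')\cdot\dot w$ is a linear combination of terms $\int a\,w'w''$. Here $a$ is an entry of $\partial g$, $b$ or $c$, and $w',w''$ are components of $(w,\partial w)$.

Write $a=a_++a_-$. Express $w',w''$ through $W^0_\pm$ by multipliers of order zero, and then replace $W^0_\pm$ by $W_\pm$. Up to $O(\theta^2e^2)$, we obtain a sum of terms
$$I=\langle\mathfrak m[a_\sigma,W_\mu],W_\nu\rangle,\qquad\mathfrak m\in\Sigma^0,$$
where component indices are suppressed.

**Step 3: Corrections.** Let $\Phi=\sigma\Lambda(\eta)+\mu\Lambda(\zeta)-\nu\Lambda(\zeta+\eta)$, and use Lemma 3.2(i).

- If $\mu=\nu$, then $\Phi\in\Sigma^0$ and $|\Phi|\gtrsim\langle\eta\rangle^{-1}$. So $1/\Phi\in\Sigma^0$.
- If $\mu\ne\nu$, then $\Phi\in\Sigma^1$ and $|\Phi|\gtrsim\langle\zeta\rangle\langle\eta\rangle^{-2}$. So $1/\Phi\in\Sigma^{-1}$.

Put $R=\frac{\mathfrak m}{i\Phi}[a_\sigma,\cdot]$. Then $\langle RW_\mu,W_\nu\rangle=O(\theta e^2)$. By (2.1), (a) and (5.2),
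$$\frac d{dt}\langle RW_\mu,W_\nu\rangle=-I+i\big\langle(R\operatorname{Op}(q_\mu)-\operatorname{Op}(q_\nu)^*R)W_\mu,W_\nu\big\rangle+O(\theta^2e^2+e\|h\|_{L^2}).$$
The operator in parentheses has norm $O(\theta^2)$ on $L^2$. For $\mu\ne\nu$ this holds because $R$ has order $-1$. For $\mu=\nu$ it holds because $[R,\operatorname{Op}(q_\mu)]$ and $\operatorname{Op}(q_\mu)-\operatorname{Op}(q_\mu)^*$ have order $0$.

Finally, $\|\mathcal Pw\|_{H^{-1}}\lesssim\theta e+\|h\|_{L^2}$ and $(\partial_t+i\Lambda)W_+^0=\mathcal Pw$. So (b) gives
$$\frac d{dt}\operatorname{Re}\langle v,W_+^0\rangle=\int h'\cdot\dot w+O(\theta^2e^2+e\|h\|_{L^2}).$$
The lemma follows with $E=E_0+\operatorname{Re}\sum\langle RW_\mu,W_\nu\rangle-2\operatorname{Re}\langle v,W^0_+\rangle$. ∎

Suppose that $a$ is a smooth function of the derivatives of $u$ of order at most $k$, vanishing at the origin. Then $\mathcal Pa$ is at least quadratic in derivatives of $u$, because $\mathcal Pu=F$. After eliminating higher time derivatives with the equation, we see that (a) holds with $\theta=C\mathcal D_K$, provided $K\ge K_0+k+5$. In the applications below, $k$ depends only on $d$.

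### 5.2. High derivatives

Let $w=(\partial^\alpha u)_{|\alpha|\le N}$, so that $e\approx\mathcal E_N$. By the Leibniz rule and the Moser estimates,
$$\mathcal P\partial^\alpha u=\sum G^{jk}\partial_j\partial_k\partial^\alpha u+\sum\mathrm{const}\cdot\partial^\beta u'\,\partial^\gamma u''+h_\alpha,\qquad\|h_\alpha\|_{L^2}\lesssim\mathcal D_2^2\,\mathcal E_N.$$
Here $u',u''$ are components of $(u,\partial u)$, $|\beta|\le|\gamma|\le N$ and $|\beta|+|\gamma|\le N+1$.

Let $\ell$ be the loss in Lemma 3.1 for the symbols $1/\Phi_{\mu\nu}$. Products with $|\beta|\le\ell+3$ are put into the terms $b^j\partial_jw+cw$ of (5.1). The remaining products form $h'$, and in them $|\beta|,|\gamma|\le N-\ell-3$. To each of these we associate
$$v=\sum_{\mu,\nu}\frac1{i\Phi_{\mu\nu}}\big[\partial^\beta u'_\mu,\partial^\gamma u''_\nu\big].$$
By (2.1), $(\partial_t+i\Lambda)v-\partial^\beta u'\partial^\gamma u''$ is a sum of similar terms in which $u'_\mu$ is replaced by $\Lambda^{-1}\mathcal Pu'$, or $u''_\nu$ by $\Lambda^{-1}\mathcal Pu''$.

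The functions $u'$, $\dot u'$ and $\mathcal Pu'$ are smooth functions of $(\nabla^{\le3}u,\nabla^{\le2}\dot u)$ vanishing at the origin, and the last vanishes to second order. Hence, for $k\le K-3$,
$$\|u'_\mu\|_{H^{N-2}}\lesssim\mathcal E_N,\quad\|u'_\mu\|_{W^{k,\infty}}\lesssim\mathcal D_K,\quad\|\mathcal Pu'\|_{H^{N-2}}\lesssim\mathcal D_K\mathcal E_N,\quad\|\mathcal Pu'\|_{W^{k,\infty}}\lesssim\mathcal D_K^2.$$
Lemma 3.1 and (3.1), with $s=N-2$ and $k=2\ell+4$, now give (b) with $\theta=C\mathcal D_K$. Note that $K$ does not depend on $N$. Lemma 5.1, (4.3) and Gronwall's inequality yield
$$\mathcal E_N(t)\lesssim\varepsilon(1+t)^\delta.\tag{5.3}$$

### 5.3. Weighted norms

Fix $N_1=N_1(d)$ large compared with the loss $\ell$ of the symbols $\mathfrak b_{\mu\nu}$, and then fix $K$ large compared with $K_0$ and $N_1$.

The commutators $[L,\partial_j]$ are constant vector fields. Also $Q=\sum b^j\partial_ju+cu$, where $b^j,c$ are smooth functions of $(u,\partial u)$ vanishing at the origin. It follows that
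$$w=(\partial^\alpha Lu,\ \partial^\alpha\partial u,\ \partial^\alpha u)_{|\alpha|\le N_1}$$
solves a system (5.1) with $g=G$ and $h=h'=0$. Its coefficients involve at most $N_1+2$ derivatives of $u$. By (1.2) and the equation, $e(0)\lesssim\varepsilon$.

Similarly, $\mathcal P(xu)=xF-2\partial_xu$. So $w=(\partial^\alpha(xu))_{|\alpha|\le N_1}$ solves a system (5.1) with $h'=0$ and $\|h\|_{L^2}\lesssim\mathcal E_N$. Lemma 5.1 and (5.3) give
$$\|(Lu,\partial_tLu)\|_{H^{N_1+1}\times H^{N_1}}+(1+t)^{-1}\|(xu,x\dot u)\|_{H^{N_1+1}\times H^{N_1}}\lesssim\varepsilon(1+t)^\delta.\tag{5.4}$$

### 5.4. The profile

Lemma 3.1, (3.1) and interpolation give
$$\|B\|_{H^{N-\ell}}\lesssim\mathcal D_K\mathcal E_N,\qquad\|B\|_{W^{K,\infty}}\lesssim\mathcal D_{K+\ell}^2\lesssim\mathcal D_K^{3/2}\mathcal E_N^{1/2}.$$
Let $\mathcal N=(\partial_t+i\Lambda)\psi$. By (4.1), $\mathcal N-\mathcal C(\psi)$ is at least quartic, so its $L^2$ norm is $O(\mathcal D_K^3\mathcal E_N)$. These bounds prove (4.5). They also give $\|V\|_{H^{4M}}\lesssim\varepsilon(1+t)^\delta$.

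By (3.3), it remains to bound $\|xV\|_{L^2}$. A computation on the Fourier side shows that
$$\Lambda e^{-it\Lambda}(xV)=[\Lambda,x]\psi+iL\psi-ix\mathcal N.$$
The operator $[\Lambda,x]$ has order zero. Since $\mathcal N$ is at least cubic, Lemma 3.1 and (5.4) give
$$\|x\mathcal N\|_{L^2}\lesssim\mathcal D_K^2\,\varepsilon(1+t)^{1+\delta}\lesssim\varepsilon(1+t)^\delta.$$
Next,
$$2LU=\Lambda Lu+i\partial_tLu+[x,\Lambda]\dot u-i\partial_xu,$$
so $\|LU\|_{H^{N_1}}\lesssim\varepsilon(1+t)^\delta$. Finally, $L$ is a derivation, and
$$L\big(\phi(X-X')\big)=(L\phi+x'\dot\phi)(X-X').$$
The representation in Lemma 3.1 therefore gives $\|LB\|_{L^2}\lesssim\mathcal D_K(\|LU\|_{H^{N_1}}+\mathcal E_N)$. Thus $\|xV\|_{L^2}\lesssim\varepsilon(1+t)^\delta$, and (4.4) follows. ∎

## 6. Proof of Proposition 4.2

### 6.1. The cubic symbol on the resonant set

**Lemma 6.1.** *Let $p_j=(\sigma_j\Lambda(\zeta_j),\zeta_j)$, and suppose $\sum\sigma_j\Lambda(\zeta_j)=\Lambda(\sum\zeta_j)$. Then*
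$$\mathfrak c_\sigma(\zeta_1,\zeta_2,\zeta_3)=\frac{i\,\mathcal A(p_1,p_2,p_3)}{2\Lambda(\zeta_1)\Lambda(\zeta_2)\Lambda(\zeta_3)}.$$

*Proof.* Insert the function (2.3) into (4.1), and let $\{\cdot\}$ denote the coefficient of $s_1s_2s_3e_{p_1+p_2+p_3}$. The left side contributes nothing, since $(\partial_t+i\Lambda)e_{p_1+p_2+p_3}=0$. As $\mathcal Pu=F_2(u^{(1)})$, we obtain
$$-\{\mathcal S(F_2(u^{(1)}),U)\}=\tfrac i2\{F_2(u)\}.$$
By (4.2), $\{\mathcal C(U)\}=\frac i2\{F_3(u)+F_2(u)\}=3i\mathcal A$.

On the other hand, the linear part of $U^\pm$ is $\sum_{\sigma_j=\pm}s_j\Lambda(\zeta_j)e_{p_j}$. So $\{\mathcal C(U)\}=6\,\mathfrak c_\sigma\prod_j\Lambda(\zeta_j)$. ∎

### 6.2. Truncated profiles

**Lemma 6.2.** *Assume (H). Let $g=f^\lambda$ be independent of time. Let $\varphi\in C_c^\infty(T,2T)$ satisfy $|\varphi^{(j)}|\lesssim_j(\lambda^2/T)^j$ for all $j\ge0$. Then, uniformly in $n$ and $z$,*
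$$\int\varphi(t)\Big(\mathcal C_t(g)^\sharp_n(z)-\frac1t\mathcal R(g^\sharp)_n(z)\Big)dt=O\big(\lambda^CT^{-1}\|f\|_{Y^0}^3\big).$$

*Proof.* Normalize $\|f\|_{Y^0}=1$, and let $\zeta=(\omega_n\sinh z,n)$. Both terms vanish unless $|\zeta|\le3\lambda$. The quantity $\mathcal C_t(g)_n^\sharp(z)$ is a sum, over $\sigma$ and over $O(\lambda^{2d})$ triples $(n_j)$, of the integrals
$$\iint e^{it\Psi}\,\mathfrak c_\sigma(\sigma_1\zeta_1,\sigma_2\zeta_2,\sigma_3\zeta_3)\prod_j\hat g(\zeta_j)^{\sigma_j}\,d\xi_1d\xi_2,\qquad\Psi=\Lambda(\zeta)-\sum\sigma_j\Lambda(\zeta_j).$$
Here $\sum\sigma_j\zeta_j=\zeta$, and the superscript $-$ means complex conjugation.

Write $\xi_j=\omega_{n_j}\sinh z_j$. Then $\partial_{\xi_j}\Psi=\sigma_j(\tanh z_3-\tanh z_j)$ for $j=1,2$. We work on the ball $|(\xi_1,\xi_2)|\le C\lambda^2$, where this implies
$$|z_1-z_3|+|z_2-z_3|\lesssim\lambda^C|\nabla\Psi|.$$
Adding and subtracting $\xi-\sum\sigma_j\xi_j=0$ gives $\Psi=\omega_ne^{\pm z}-\sum\sigma_j\omega_{n_j}e^{\pm z_j}$. With $\varpi=\sum\sigma_j\omega_{n_j}$, we therefore have, for both signs,
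$$\omega_ne^{\pm z}=\varpi e^{\pm z_3}+\Psi+O(\lambda^C|\nabla\Psi|).\tag{6.1}$$

**Case 1: $\varpi\ne\omega_n$.** The number $\omega_n$ lies between $\omega_ne^{z-z_3}$ and $\omega_ne^{z_3-z}$. So (6.1) implies
$$|\omega_n-\varpi|\lesssim\lambda^C(|\Psi|+|\nabla\Psi|).$$
By Lemma 3.2(ii), $|\Psi|+|\nabla\Psi|\gtrsim\lambda^{-C}$. Put $t=Ts$ and apply Lemma 3.3(i) to the phase $s\Psi$ in the variables $(s,\xi_1,\xi_2)$. The contribution is $O(\lambda^CT^{-2})$.

**Case 2: $\varpi=\omega_n$.** Now $\sigma$ is one of the three permutations of $(+,+,-)$, and these contribute equally. Take $\sigma=(+,+,-)$, so that $(n_1,n_2,n_3)\in\Gamma_n$. Subtracting the two relations (6.1) gives $|z-z_3|\lesssim\lambda^C|\nabla\Psi|$. Hence Lemma 3.3(ii) applies at the critical point $z_1=z_2=z_3=z$, where $\Psi=0$.

With $h_j=(\omega_{n_j}\cosh^3z)^{-1}$, the Hessian at this point is
$$\Psi''=\begin{pmatrix}h_3-h_1&h_3\\h_3&h_3-h_2\end{pmatrix},\qquad\det\Psi''=-\frac{\omega_n}{\omega_{n_1}\omega_{n_2}\omega_{n_3}\cosh^6z}.$$
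Its signature is zero. By Lemma 6.1, the integral equals
$$\frac{\pi i}t\,\frac{\mathcal A(p_{n_1},p_{n_2},-p_{n_3})}{\sqrt{\omega_n\omega_{n_1}\omega_{n_2}\omega_{n_3}}}\,g^\sharp_{n_1}g^\sharp_{n_2}\overline{g^\sharp_{n_3}}+O(\lambda^Ct^{-2}).$$
The main terms add up to $t^{-1}\mathcal R(g^\sharp)_n$. ∎

### 6.3. Completion of the proof

Let $r=a(t)-a(T)-\int_T^t\mathcal R(a)\,ds/s$. We first estimate $r$ in the weak norm
$$\|r\|_*=\sup_{n,z_0}\|r_n\|_{L^2(z_0,z_0+1)}.$$
It satisfies $\|f^\sharp\|_*\lesssim\|f\|_{L^2}$. By Lemma 3.1, (3.4), (3.5) and Sobolev embedding,
$$s\|\mathcal C_s(g)-\mathcal C_s(g')\|_{L^2}+\|\mathcal R(g^\sharp)-\mathcal R(g'^\sharp)\|_*\lesssim\big(\|g\|_{W^{\ell,1}}+\|g'\|_{W^{\ell,1}}\big)^2\|g-g'\|_{W^{\ell,1}}.\tag{6.2}$$
In particular, (4.4) and (4.5) give $\|\partial_sV\|_{L^2}\lesssim\varepsilon T^{3\delta-1}$ on $[T,t]$.

Let $\lambda=2T^\vartheta$. Split $[T,t]$ into $O(\lambda)$ intervals $I$ of length at most $T/\lambda$. Pick $s_I\in I$ and put $g_I=V(s_I)^\lambda$. By (3.2) and (3.3), for $s\in I$,
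$$\|V(s)-g_I\|_{L^2}\lesssim\varepsilon T^{3\delta}\lambda^{-3/4},\qquad\|V(s)-g_I\|_{W^{M-1,1}}\lesssim\varepsilon T^{3\delta}\lambda^{-1/(2M)}.$$
Choose $\varphi_I$ as in Lemma 6.2, supported in $I$ and equal to $1$ there outside a set of measure $O(T\lambda^{-2})$.

Write $r=\int_T^t\big((\partial_sV)^\sharp-s^{-1}\mathcal R(V^\sharp)\big)ds$. Replace $\partial_sV$ by $\mathcal C_s(V)$, using (4.5). On each $I$ replace $V$ by $g_I$ and $\mathbf 1_I$ by $\varphi_I$, using (6.2). Then apply Lemma 6.2. The result is
$$\|r\|_*\lesssim\varepsilon T^{5\delta}\big(T^{-1/3}+\lambda^{-1/(2M)}+\lambda^CT^{-1}\big)\lesssim\varepsilon T^{-\kappa_1},$$
if first $\vartheta$ and then $\varepsilon$ are small. The exponent $\kappa_1>0$ does not depend on $\varepsilon$.

By (2.5), (3.4) and (4.4), for $0<h\le1$,
$$\|r\|_{Z^{M-\ell}}+h^{-1/8}\|r(\cdot+h)-r\|_{Z^{M-\ell}}\lesssim\varepsilon T^{3\delta}.\tag{6.3}$$
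Averaging over an interval of length $h=T^{-\kappa_1}$ gives
$$|r_n(z)|\lesssim h^{-1/2}\|r\|_*+\varepsilon h^{1/8}T^{3\delta}\lesssim\varepsilon T^{-\kappa_1/10}.$$
Use this bound where $\Lambda_n(z)\le T^c$, and use (6.3) elsewhere, with $c>0$ small and fixed. For small $\varepsilon$ we obtain $\|r\|_{Z^{M-\ell-1}}\lesssim\varepsilon T^{-\kappa}$. ∎

## 7. Proof of Theorem 1.3

Every positive rational number is a sum of four rational squares, and a solution may be independent of some of the variables $y_j$. So we may assume $d\in\{3,4\}$.

Choose $n_*\in\mathbb Q^d$ with $|n_*|=m$, and a plane $\Pi\subset n_*^\perp$ spanned by two rational vectors. For $k\in\Pi$ put
$$n(k)=k+\frac{|k|^2}{2m^2}\,n_*,\qquad\omega(k)=m+\frac{|k|^2}{2m}.$$
Then $\omega(k)^2=m^2+|n(k)|^2$. Let $n=n(k^1)+n(k^2)-n(k^3)$ and $\varpi=\omega(k^1)+\omega(k^2)-\omega(k^3)$. Direct expansion gives
$$m^2+|n|^2-\varpi^2=|k^1+k^2-k^3|^2-|k^1|^2-|k^2|^2+|k^3|^2=2(k^1-k^3)\cdot(k^2-k^3).\tag{7.1}$$
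If this number vanishes, then $(n,\varpi)=(n(k),\omega(k))$ with $k=k^1+k^2-k^3$.

### 7.1. A chain of rectangles

**Lemma 7.1.** *For every $J\ge2$ there are sets $S=\{q_0,\dots,q_J,k_0,\dots,k_J\}\subset\Pi\cap\mathbb Z^d$ of $2J+2$ nonzero points, with $n(S)\subset\mathbb Z^d$ and with $\Omega=\omega(q_0)$ arbitrarily large, such that the following holds. Here $w(k)=\omega(k)/\Omega$.*

*(a) For $1\le j\le J$, the points $q_0,k_{j-1},k_j,q_j$ are consecutive vertices of a rectangle. Any three points of $S$ that form a right angle are consecutive vertices of one of these rectangles.*

*(b) $1\le w(q_j)\le3$ and $20+j/2\le w(k_j)\le21+2j$.*

*(c) For $1\le j\le J$,*
$$\Big|\frac2{w(k_{j-1})}+\frac2{w(q_j)}-\frac2{w(k_j)}-1\Big|<J^{-16}.$$

*Proof.* We construct rational points with these properties for $\bar w(k)=|k|^2/|q_0|^2$ in place of $w$. All inequalities will be strict, except that $\bar w(q_0)=1$. We then dilate $S$ by a large integer that clears all denominators. Under this dilation $w$ tends to $\bar w$, and the lemma follows.

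Take any rational $q_0\ne0$ in $\Pi$, and $k_0=\frac92q_0$. We proceed by induction, and require also that no three points be collinear. Given the points of index less than $j$, choose a rational $e\in\Pi\setminus\{0\}$ perpendicular to $k_{j-1}-q_0$. Put
$$q_j=q_0+se,\qquad k_j=k_{j-1}+se.$$
Then $\bar w(k_j)=\bar w(k_{j-1})+\bar w(q_j)-1$, and $\bar w(q_j)$ takes all values greater than $1$ as $s$ varies. The expression inside the modulus in (c) is positive when $\bar w(q_j)=3/2$ and negative when $\bar w(q_j)=3$. So (b) and (c) hold for all $s$ in some open interval.

It remains to show that only finitely many $s$ create an unwanted coincidence, collinearity or right angle. Each of these is a polynomial equation in $s$, so it suffices to check that none holds identically.

Let $x_0\in\{q_0,k_{j-1}\}$. The line $x_0+\mathbb Re$ contains no old point other than $x_0$. Indeed, such a point would give a right angle with side $[q_0,k_{j-1}]$, and this segment is not a side of an earlier rectangle. Hence a new point is not identically collinear with two old ones. The new points move with $s$, and so does the line through them. So no coincidence or collinearity holds identically.

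Now consider an angle involving a new point. The scalar product of its two sides has leading term $s^2|e|^2$, except in the following two cases.

- One side joins the two new points. The other joins $x_0+se$ to an old point $a$. The angle is right only if $a\in x_0+\mathbb Re$, that is, $a=x_0$.
- One side joins two old points $a,b$. The other joins $b$ to $x_0+se$. If the angle is right for all $s$, then $a-b\perp e$ and $b\in x_0+\mathbb Re$. So $b=x_0$, and $a$ lies on the line through $q_0$ and $k_{j-1}$. Hence $\{a,b\}=\{q_0,k_{j-1}\}$.

In both cases an identically right angle is a corner of the new rectangle. We can therefore choose an admissible rational $s$. ∎

### 7.2. Transfer along the chain

By (a), if $k^1,k^2,k^3\in S$ and (7.1) vanishes, then $k^1+k^2-k^3\in S$. Summing over such triples, consider the system
$$i\,w(k)\,\partial_\tau C_k=\sum_{\substack{k^1+k^2-k^3=k\\ (k^1-k^3)\cdot(k^2-k^3)=0}}C_{k^1}C_{k^2}\overline{C_{k^3}},\qquad k\in S.\tag{7.2}$$
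It conserves $\sum w(k)|C_k|^2$, so its solutions are global.

**Lemma 7.2.** *There is an absolute constant $J_0$ such that, for $J\ge J_0$, (7.2) has a solution with $|C_k(\tau)|\le2$ for all $k,\tau$, and*
$$\sum_k|C_k(0)|\le2,\qquad C_k(0)=0\ \text{ if }w(k)>21,\qquad|C_{k_J}(\tau_J)|\ge2J^{-13},$$
*where $\tau_J=\frac\pi2J^8$.*

*Proof.* Let $\gamma=J^{-8}$, $\eta=J^{-12}$ and $\lambda_j=\sqrt{j(J+1-j)}$. Put
$$\beta_j=\tfrac12\gamma\lambda_j\sqrt{w(k_{j-1})w(k_j)},\qquad\text{so that}\quad\gamma\le\beta_j\lesssim\gamma J^2.$$
At $\tau=0$ take $C_{q_0}=1$ and $C_{k_0}=\eta$. For $j\ge1$ take $C_{q_j}=\beta_j$ and $C_{k_j}=0$. The bound $|C_k|\le2$ follows from the conservation law.

Let $\Sigma=\sum|C_k|^2$. The right side of (7.2) is $(2\Sigma-|C_k|^2)C_k$ plus one term for each rectangle containing $k$. For $k=k_j$ these extra terms are
$$2C_{q_j}\overline{C_{q_0}}\,C_{k_{j-1}}+2C_{q_0}\overline{C_{q_{j+1}}}\,C_{k_{j+1}},$$
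where the first is absent if $j=0$ and the second is absent if $j=J$. This coupling is Hermitian, so $\sum_jw(k_j)|C_{k_j}|^2=\eta^2$ for all $\tau$.

It follows that the extra terms in the equations for $q_0,\dots,q_J$ are $O(\eta^2)=O(\gamma^3)$. On $[0,\tau_J]$ the moduli $|C_{q_j}|$ therefore change by $O(\gamma^2)$. So $2\Sigma-|C_k|^2$ equals $1+O(\gamma^2J^5)$ for $k=q_0$, and $2+O(\gamma^2J^5)$ for all other $k$. Integrating, we find
$$C_{q_0}=e^{-i\tau}\big(1+O(\gamma J^5)\big),\qquad C_{q_j}=\beta_je^{-2i\tau/w(q_j)}\big(1+O(\gamma J^5)\big).$$

Put $b_j=\sqrt{w(k_j)}\,e^{2i\tau/w(k_j)}C_{k_j}$. By (c), the phases in the equation for $b_j$ cancel up to $O(\gamma)$. Hence
$$i\partial_\tau b_j=\gamma(\lambda_jb_{j-1}+\lambda_{j+1}b_{j+1})+r_j,\qquad\|r\|_{\ell^2}\lesssim\gamma^2J^6\eta.$$
Without $r$ this evolution is unitary, and the solution with our initial data is
$$b_j=\eta\binom Jj^{1/2}(\cos\gamma\tau)^{J-j}(-i\sin\gamma\tau)^j,$$
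as one checks by differentiation (compare [CDEL]). Duhamel's formula gives $|b_J(\tau_J)|=\eta(1+O(J^{-2}))$. Since $w(k_J)\le21+2J$, the lemma follows. ∎

By (7.2), each $\tau$-derivative of this solution is bounded on $\mathbb R$ by a constant that depends on $J$ but not on $\Omega$.

### 7.3. An approximate solution

Let $s=N+1\ge14$, and let $\varepsilon$ be small. For $l\ge1$ put $J_l=4^lJ_0$. Choose $\chi_l\in C_c^\infty(2^{-l},2^{1-l})$ with $0\le\chi_l\le1$ and $\chi_l=1$ on an interval of length $2^{-l-1}$. Take $S$ and $(C_k)$ from Lemmas 7.1 and 7.2 with $J=J_l$ and with $\Omega=\Omega_l$ very large. Below, $K_l$ denotes constants that depend on $l$ but not on $\Omega_l$.

We work in the region $t\ge1$, $0<z<1$, where $\rho\approx t$. With $\alpha_l=\varepsilon2^{-l}\Omega_l^{-s}$, set
$$c_k=\alpha_l\chi_l(z)\,C_k\Big(\frac{3\alpha_l^2\chi_l(z)^2}{2\Omega_l}\log\rho\Big),\qquad v^0=2\operatorname{Re}\sum_{k\in S}c_k\,e^{i(n(k)\cdot y-\omega(k)\rho)}.$$
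For $u=\rho^{-1/2}v$ one has
$$\rho^{1/2}(\mathcal Pu+u^3)=(\partial_\rho^2-\Delta_y+m^2)v+\rho^{-1}v^3+\rho^{-2}\big(\tfrac14-\partial_z^2\big)v.\tag{7.3}$$

Expand $(v^0)^3$ as a sum of terms $g\,e^{i(n\cdot y-\varpi\rho)}$. By (7.2),
$$2i\omega(k)\,\rho\,\partial_\rho c_k=3\sum c_{k^1}c_{k^2}\overline{c_{k^3}}.$$
So in (7.3), the terms of $(v^0)^3$ for which (7.1) vanishes, and their conjugates, cancel against the terms containing $-2i\omega(k)\partial_\rho c_k$ and their conjugates.

All other terms satisfy $|\omega_n^2-\varpi^2|\ge\min(2,8m^2)$. For mixed signs this follows from (7.1) and $S\subset\mathbb Z^d$. For three equal signs it follows from $\varpi^2-|n|^2\ge9m^2$. Summing over these terms, put
$$v^1=-\frac1\rho\sum\frac{g}{\omega_n^2-\varpi^2}\,e^{i(n\cdot y-\varpi\rho)},\qquad u_l=\rho^{-1/2}(v^0+v^1),$$
and extend $u_l$ by zero.

By (7.3), $\mathcal Pu_l+u_l^3$ is a sum of at most $K_l$ terms $\rho^{-5/2}\tilde g\,e^{i(n\cdot y-\varpi\rho)}$, with $|n|+|\varpi|\le K_l\Omega_l$. Since $\alpha_l^2\Omega_l\le1$, each $\tilde g$ satisfies
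$$|(\rho\partial_\rho)^a\partial_z^b\tilde g|\le K_l\alpha_l(1+|\log\rho|)^C\qquad(a+b\le s).$$

Let $u^*=\sum_lu_l$ and $\mathcal G=\mathcal Pu^*+(u^*)^3$. The $u_l$ have disjoint supports, so $\mathcal G$ is the sum of their errors. Note that $K_l\alpha_l\Omega_l^{s-1}=\varepsilon2^{-l}K_l/\Omega_l$. Also, each derivative $\partial_t$ or $\partial_x$ that falls on $c_k$ gains a factor $t^{-1}$, up to logarithms. Hence, if the $\Omega_l$ are large enough,
$$\|\mathcal G\|_{H^{s-1}}+\|L\mathcal G\|_{H^{s-1}}\le\varepsilon t^{-15/8},\qquad\|u^*\|_{W^{s-1,\infty}}\le\varepsilon t^{-1/2},\qquad\|Lu^*\|_{W^{s-1,\infty}}\le\varepsilon t^{-1/4}.\tag{7.4}$$

We need two further facts about the top norm.

First, for $1\le t\le l$ the argument of $C_k$ is $O(K_l/\Omega_l)$. In the $H^s\times H^{s-1}$ norm of $(u_l,\dot u_l)$, we may then replace $C_k$ by $C_k(0)$, drop $v^1$, and drop the terms in which a derivative misses the exponential. The total error is at most $\varepsilon2^{-l}K_l/\Omega_l$. By Lemma 7.2,
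$$\|(u_l,\dot u_l)\|_{H^s\times H^{s-1}}\lesssim\varepsilon2^{-l}\qquad(1\le t\le l).\tag{7.5}$$
Thus $u^*\in C_tH^s\cap C_t^1H^{s-1}$ on $[1,\infty)$. Its data at $t=1$ have size $O(\varepsilon)$ and are supported in $|x|\le1$.

Second, define $t_l$ by $3\alpha_l^2\log t_l=2\Omega_l\tau_{J_l}$. At $t=t_l$, on the set where $\chi_l=1$, the argument of $C_k$ is $\tau_{J_l}+O(1/\Omega_l)$. The frequencies $\pm n(k)$, $k\in S$, are all distinct, since $n(k)\cdot n_*>0$. So on this set the Fourier coefficient of $u^*$ in $y$ at the frequency $n(k_{J_l})$ has modulus at least $\rho^{-1/2}\alpha_lJ_l^{-13}$. As $|n(k_{J_l})|\gtrsim J_l\Omega_l$ and $dx\approx t\,dz$,
$$\|u^*(t_l)\|_{H^s}\gtrsim2^{-l/2}\alpha_lJ_l^{-13}(J_l\Omega_l)^s\ge\varepsilon2^{-3l/2}J_l\longrightarrow\infty.\tag{7.6}$$

### 7.4. The exact solution

We seek $u=u^*+r$, where
$$\mathcal Pr=-\mathcal G-3(u^*)^2r-3u^*r^2-r^3,\tag{7.7}$$
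and solve by Duhamel's formula from $t=+\infty$. Use the norm
$$|||r|||=\sup_{t\ge1}t^{3/4}\|(r,\dot r)\|_{H^s\times H^{s-1}}.$$
The space $H^{s-1}$ is an algebra, since $d\le4$. By (7.4), the right side of (7.7) is bounded in $H^{s-1}$ by
$$Ct^{-7/4}\big(\varepsilon+(\varepsilon+|||r|||)^2|||r|||\big),$$
and the analogous bound holds for differences. The contraction principle gives a solution with $|||r|||\lesssim\varepsilon$. By (7.6), $\|u(t_l)\|_{H^s}\to\infty$.

It remains to bound the weighted norm at $t=1$. Let $r_T$ be the fixed point obtained when $\mathcal G$ is replaced by $\chi(\rho/T)\mathcal G$. Then $|||r_T-r|||\to0$ as $T\to\infty$. By finite speed of propagation applied to the Picard iterates, $r_T$ has compact support in $\{t\ge1\}$. Moreover,
$$\mathcal PLr_T=-\chi(\rho/T)L\mathcal G-3(u^*+r_T)^2Lr_T-(6u^*r_T+3r_T^2)Lu^*.$$
By (7.4), the right side is bounded in $H^{s-2}$ by $C\varepsilon t^{-3/2}+C\varepsilon^2t^{-1}\|Lr_T\|_{H^{s-2}}$. The backward energy estimate gives, uniformly in $T$,
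$$\|(Lr_T,\partial_tLr_T)\|_{H^{s-1}\times H^{s-2}}\lesssim\varepsilon t^{-1/2}.$$

At $t=1$ we have
$$x\dot r_T=Lr_T-\partial_xr_T,\qquad x\ddot r_T=\partial_tLr_T-\partial_xr_T-\partial_x\dot r_T,$$
$$\Lambda^2(xr_T)=x\mathcal Pr_T-x\ddot r_T-2\partial_xr_T.$$
The first identity gives $\|x\dot r_T\|_{H^{s-1}}\lesssim\varepsilon$. The other two, with (7.7), give $\|xr_T\|_{H^s}\lesssim\varepsilon+\varepsilon^2\|xr_T\|_{H^{s-2}}$, so $\|xr_T\|_{H^s}\lesssim\varepsilon$. These bounds pass to the limit $T\to\infty$.

Together with (7.5), they show that $u(1+\cdot)$ satisfies (1.2) with $C\varepsilon$ in place of $\varepsilon$. Since $\varepsilon$ can be taken arbitrarily small, Theorem 1.3 is proved. ∎

## Appendix A. The null condition for Lagrangian equations

**Lemma A.1.** *The Euler–Lagrange equation of (1.3) satisfies the null condition.*

*Proof.* The equation is $\mathcal Pu=\tilde F$, with $\tilde F=P_u-\sum_j\partial_j(P_{\partial_ju})$. The normalization $G^{00}=0$ multiplies $\tilde F-\mathcal Pu$ by a function of $(u,\partial u)$ equal to $1$ at the origin. In (2.3), $u^{(2)}$ is determined by the requirement that this expression be $O(|s|^3)$, and $\mathcal A$ is read off from its cubic part. Neither is changed by the multiplication. So we may compute (2.2) with $\tilde F$.

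Let $\pi_3,\pi_4$ be the symmetric symbols of the cubic and quartic parts of $P$. Then
$$\tilde F_r(p_1,\dots,p_r)=(r+1)\,\pi_{r+1}(p_1,\dots,p_r,-p_1-\dots-p_r),\qquad r=2,3.$$
With $p_4=-p_1-p_2-p_3$, formula (2.2) becomes
$$\mathcal A=4\pi_4(p_1,p_2,p_3,p_4)+6\sum\frac{\pi_3(p_a,p_b,-p_a-p_b)\,\pi_3(p_c,p_e,-p_c-p_e)}{\mathcal P(p_a+p_b)},$$
where the sum runs over the three partitions of $\{1,2,3,4\}$ into pairs $\{a,b\}$, $\{c,e\}$.

Since $\mathcal P(p_a+p_b)=\mathcal P(p_c+p_e)$, the right side is a symmetric function $\mathcal M(p_1,p_2,p_3,p_4)$. Since $P$ is real, changing the sign of all four arguments conjugates $\mathcal M$. For the indices in Definition 2.1 we have $p_{n_1}+p_{n_2}=p_{n_3}+p_n$. Therefore
$$\mathcal A(p_{n_1},p_{n_2},-p_{n_3})=\mathcal M(p_{n_1},p_{n_2},-p_{n_3},-p_n)=\overline{\mathcal M(p_n,p_{n_3},-p_{n_2},-p_{n_1})}=\overline{\mathcal A(p_n,p_{n_3},-p_{n_2})}.\qquad∎$$
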